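\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\var}{var}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}

\title[Rational points in the specialization locus]{Rational points in the specialization locus of families of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the locus in the base of an abelian scheme where sections acquire new linear relations, which is the analogue of the Noether-Lefschetz locus for $1$-motives. Assuming the Bombieri-Lang conjecture, we determine exactly when its points of bounded degree are Zariski dense. This extends Silverman's specialization theorem to bases of any dimension. We give applications to linear relations between rational points of curves and to the specialization of algebraic cycles.
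\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a smooth variety over a number field $K$ and let $A\to S$ be an abelian scheme. N\'eron \cite{Ner} proved that the specialization map $A(S)\to A_s$ is injective for all $s\in S(K)$ outside a thin set. When $S$ is a curve and $A$ has no constant part, Silverman \cite{Sil} showed that the exceptions have bounded height, so that there are finitely many of each degree. This paper concerns the corresponding statement over a base of any dimension, with ``finite'' replaced by ``not Zariski dense''.

After passing to a subscheme of a power of $A$, it is enough to treat a single section $P$ which \emph{generates} $A$, meaning that its multiples are dense in the geometric generic fibre. The \emph{specialization locus} $S^{sp}$ is the set of closed points $s$ such that $P(s)$ lies in a proper algebraic subgroup of $A_{\bar s}$. We write $S^{sp}_{\le d}$ for its points of degree at most $d$ over $K$.

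This locus plays the role of the Noether-Lefschetz locus for the $1$-motive $[\Z\to A]$. For moduli spaces of K3 surfaces, Valloni \cite{Val} deduced non-density results for the rational points of the Noether-Lefschetz locus from the Bombieri-Lang conjecture. For $S^{sp}$ the naive analogue is false: on the fibre square of an elliptic surface, the equations $x_1=nx_2$ give a dense set of such points of bounded degree. Our main result says that this is essentially the only source of density.

To state it, let $\Omega$ be an algebraic closure of $K(S)$. For an abelian variety $B/\Omega$, let $k_B\subset\Omega$ be its smallest algebraically closed field of definition, and put $\var(B)=\mathrm{trdeg}(k_B/\Q)$. For $Q\in B(\Omega)$, let $\Loc(Q)\subset B$ be the smallest closed subvariety defined over $k_B$ which contains $Q$. It is the set swept out by $Q$ while the moduli of $B$ stay fixed. The \emph{stabilizer} of $Q$ is the group of translations preserving $\Loc(Q)$.

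\begin{defi}
The pair $(A,P)$ is \emph{flexible} if there are a simple abelian variety $B/\Omega$, an integer $r\ge2$ and a surjection $\varphi\colon A_\Omega\to B^r$ such that $\varphi(P)$ has infinite stabilizer.
\end{defi}

By the Bombieri-Lang conjecture we mean the statement that rational points are not Zariski dense on any positive-dimensional variety of general type over a number field.

\begin{thm}\label{main}
Let $P$ be a section which generates $A$.
\begin{enumerate}
\item If $(A,P)$ is flexible, then $S^{sp}_{\le d}$ is Zariski dense for some $d$.
\item Assume the Bombieri-Lang conjecture. If $(A,P)$ is not flexible, then $S^{sp}_{\le d}$ is not Zariski dense for any $d$.
\end{enumerate}
\end{thm}

\begin{cor}\label{silverman}
Assume the Bombieri-Lang conjecture. Suppose that every simple factor $B$ of $A_\Omega$ satisfies $\dim S-\var(B)<\dim B$, as is the case when they all have maximal variation. Then, for each $d$, the map $A(S)\to A_s$ is injective at all points of degree at most $d$ of a dense open subset of $S$.
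\end{cor}

Ge \cite[Thm.~A]{Ge} proved this unconditionally, by bounding heights, when all simple factors have maximal variation \emph{and} dimension at least $\dim S$. If their dimension exceeds $\dim S$, the degree restriction can be dropped \cite[Prop.~7.5]{BCGT}. When $\dim S$ is larger, a relation cuts out a subvariety of positive dimension, and no height bound is to be expected. A deep input is also unavoidable. Holmes \cite{Hol} showed that non-density of the points of bounded degree where one section becomes torsion is already equivalent to the uniform boundedness of torsion on abelian varieties.

Over a fixed field one can avoid looking at quotients.

\begin{thm}\label{fixed}
Assume the Bombieri-Lang conjecture. Let $B\to S$ be an abelian scheme with $B_\Omega$ simple, and let $P_1,\dots,P_r$ be sections such that $(P_1,\dots,P_r)\in B^r(\Omega)$ has finite stabilizer. Then the group they generate specializes injectively at all $K$-points of a dense open subset of $S$.
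\end{thm}

These theorems give finiteness statements in the spirit of Shafarevich's conjecture on N\'eron-Severi lattices. For points $p_1,\dots,p_n$ on a smooth projective curve $C$ of genus $g\ge2$, define the \emph{relation lattice}
$$R(C,p)=\Big\{a\in\Z^n:\ \sum a_i\big((2g-2)p_i-K_C\big)\sim0\Big\}.$$

\begin{cor}\label{curves}
Assume the Bombieri-Lang conjecture, and consider $n$-pointed curves of genus $g\ge 2$ with geometrically simple Jacobian.
\begin{enumerate}
\item Over a fixed number field, only finitely many relation lattices occur.
\item Only finitely many occur over the number fields of each given degree if and only if $n\le g$.
\end{enumerate}
\end{cor}

For cycles of higher codimension there are no further exceptions. Let $f\colon\mathcal X\to S$ be smooth and projective, let $H_\Q=R^{2p-1}f_*\Q(p)$, and let $H^{ab}\subset H_\Q$ be the largest subvariation of Hodge type $\{(-1,0),(0,-1)\}$. A cycle of codimension $p$ which is homologically trivial on the fibres has a class in $H^1(S(\C),H_\Q)$.

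\begin{thm}\label{cycles}
Assume the Bombieri-Lang conjecture. Let $\Lambda$ be a finitely generated group of such cycles which injects into $H^1(S(\C),H_\Q/H^{ab})$. Then, for each $d$, the map $\Lambda\to\mathrm{CH}^p(\mathcal X_{\bar s})$ is injective at all points of degree at most $d$ of a dense open subset of $S$.
\end{thm}

The proofs take an $\ell$-adic limit of the relations along a dense sequence of points, and lift the points to the coverings obtained by dividing the limit by $\ell^n$. We show unconditionally that these coverings dominate varieties of general type. Their monodromy is not semisimple, and they need not ramify in the direction of the abelian variety. The positivity in that direction comes from the finiteness of the stabilizer.

Lifting exceptional points to coverings of general type is the strategy of \cite{Val} and of Cadoret \cite{Cad}, who formulated it for $\ell$-adic towers subject to a geometric conjecture. Over curves it was carried out by Cadoret and Tamagawa \cite{CT}, from whom we take the count of fixed points on $\ell$-adic orbits. For full level structures, the passage from log general type to general type is in \cite{AV} and \cite{Bru}. We need the pure case of Cadoret's programme as an input, and include a proof (Proposition \ref{NL} and Corollary \ref{torsion}). For elliptic curves, related consequences of Bombieri-Lang were obtained in another way by Turcas \cite{Tur}. According to \cite[\S1.4]{Tur}, Alp\"oge has just announced a proof of the Bombieri-Lang conjecture. We have not seen it, and we keep the conjecture as a hypothesis.

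\section{Moduli of pointed abelian varieties}

Varieties are quasi-projective and geometrically irreducible. We fix an embedding $\overline K\subset\C$ and a prime $\ell$. We write $\pi_1(W)$ for the topological fundamental group of $W(\C)$, and $V_\ell=V\otimes\Z_\ell$. Integral local systems are torsion-free. Over a smooth base, homomorphisms and abelian subvarieties of generic fibres extend to the abelian schemes.

We use freely the following facts on a polarizable variation of Hodge structure \cite{Sch,Del}. Its rational monodromy representation is semisimple, the isotypic components are subvariations, and the invariant part is a constant subvariation.

\subsection{The locus of a point}
The field $k_A$ is the algebraic closure of the residue field of a moduli point of $A$. Abelian subvarieties and quotients of $A$, and homomorphisms between them, are defined over $k_A$.

\begin{lemma}\label{stab}
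Let $A/\Omega$ be an abelian variety and let $P\in A(\Omega)$.
\begin{enumerate}
\item The stabilizer of $P$ is infinite if and only if $P+C\subset\Loc(P)$ for some abelian subvariety $C\neq0$. This property is invariant under isogeny.
\item Suppose that $A\subset\prod A_i$ surjects onto each factor. If each projection $P_i$ of $P$ has finite stabilizer, then so does $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set of $x$ with $x+C\subset\Loc(P)$ is closed and defined over $k_A$. If it contains $P$, it contains $\Loc(P)$. This gives the first claim.

For an isogeny $\alpha$ we have $\Loc(\alpha P)=\alpha\Loc(P)$. If this contains $\alpha(P+C)$, then $P+C\subset\Loc(P)+t$ for some $t\in\ker\alpha$. This translate contains $P$ and is defined over $k_A$, so it equals $\Loc(P)$.

For (2), we have $k_{A_i}\subset k_A$, so $\Loc(P)$ projects into $\Loc(P_i)$. Any $C\ne0$ has non-zero image in some $A_i$, and we apply (1).
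\end{proof}

\subsection{Bases of local systems}
Let $W$ be a smooth complex variety. A divisorial valuation $v$ of $\C(W)$ has a local monodromy $\gamma_v\in\pi_1(W)$, defined up to conjugacy. It is a small loop around the corresponding divisor on a smooth model.

Let $V$ be a $\Z$-local system on $W$ with monodromy group $\Gamma$. The kernel $\Gamma_0$ of reduction modulo $3$ is torsion-free; let $W_0\to W$ be the associated Galois covering. Let $f\colon W\dashrightarrow Y$ be dominant with irreducible general fibre, and assume that $V$ has finite monodromy group $F$ on this fibre. After shrinking, $f$ is a topological fibre bundle over a smooth base. So $F$ is normal in $\Gamma$, and we get a surjection $\pi_1(Y)\to\Gamma/F$. The group $\Gamma_0$ embeds into $\Gamma/F$ and defines a covering $Y_0\to Y$. The field $\C(Y_0)$ is the algebraic closure of $\C(Y)$ in $\C(W_0)$, and $V|_{W_0}$ descends to $Y_0$.

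\begin{defi}
We say that $f$ is a \emph{base} for $V$ if $\dim Y>0$ and $Y_0$ is birational to a smooth variety $Z$ of log general type, such that $V$ has non-trivial local monodromy at every divisorial valuation with no centre on $Z$.
\end{defi}

Recall that a smooth variety carrying a polarizable variation of Hodge structure with generically immersive period map is of log general type \cite{Zuo,BC}.

\begin{prop}\label{purebase}
Let $V$ be a polarizable variation of Hodge structure with infinite monodromy. Then the Stein factorization of its period map is a base for $V$.
\end{prop}

\begin{proof}
Where the period map is constant, the monodromy preserves a positive definite form and is finite. In particular the period map is not constant. By \cite[Thm.~1.1]{BBT}, the period map of $W_0$ is an algebraic map followed by a closed immersion. The connected components of its fibres are permuted by the Galois group of $W_0/W$. So its Stein factorization $W_0\dashrightarrow Y_0$ descends to a map $f\colon W\dashrightarrow Y$.

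The variation descends to $Y_0$, with generically immersive period map and unipotent local monodromies. Take a normal crossing compactification of $Y_0$, and let $Z$ be the complement of the boundary components with non-trivial monodromy. By \cite[\S9]{Gri}, the variation extends to $Z$ and has a proper period map there. So $Z$ is of log general type.

Let $w$ be a divisorial valuation with trivial monodromy. The period map extends over a small disc transverse to its divisor. By properness, $w$ has a centre on $Z$.
\end{proof}

Now let $W/K$ be smooth and let $A\to W$ be an abelian scheme with a section $P$. Put $V=H_1(A,\Z)$. The section defines an extension
\begin{equation}\label{ext}
0\to V\to E\to\Z\to0,\qquad E_w=\{(x,a)\in\mathrm{Lie}(A_w)\times\Z:\ \exp x=aP(w)\}.
\end{equation}
The completion $E_\ell$ is a lisse sheaf on the $K$-scheme $W$. Its elements above $1\in\Z_\ell$ are the compatible systems of $\ell^n$-th roots of $P$. We call $(A,P)$ \emph{isotrivial} if it becomes constant on a finite covering of $W_\C$.

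\begin{prop}\label{mixedbase}
Suppose that $P$ has finite stabilizer and that $(A,P)$ is not isotrivial. Then $V$ has a base on whose general fibre $E$ has finite monodromy.
\end{prop}

\begin{proof}
Choose a polarization. Let $\mathfrak A\to\mathcal A$ be the universal family over the fine moduli space of polarized abelian varieties with level $3$ structure. The pair $(A,P)$ gives a morphism $W_0\to\mathfrak A$. Let $X$ be the closure of its image, and let $T\subset\mathcal A$ be the image of $X$. We have $\dim X>0$. The components of the geometric generic fibre of $X\to T$ are conjugate to $\Loc(P)$. As the stabilizer is finite, they are of general type or points, by Ueno's theorem \cite[Thm.~10.9]{Uen}.

Let $\C(Y_0)$ be the algebraic closure of $\C(X)$ in $\C(W_0)$. It is stable under the Galois group of $W_0/W$, which only changes the level structure. Taking invariants defines $f\colon W\dashrightarrow Y$. The pair $(A,P)$ is constant on the general fibre of $W_0\dashrightarrow Y_0$. Hence $E$ has finite monodromy on the general fibre of $f$.

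Let $Z$ be a resolution of the normalization of $X$ in $\C(Y_0)$. We choose it so that it maps to a resolution $T'$ of the Stein factorization of $Z\to T$. The variety $T'$ is generically finite over $T\subset\mathcal A$, so it is of log general type or a point. The morphism $Z\to T'$ is proper, and its generic fibre is of general type or a point. Logarithmic Kodaira dimension is superadditive in fibrations whose generic fibre is of general type \cite[\S9]{KP}. So $Z$ is of log general type.

Let $w$ be a divisorial valuation of $\C(Z)$ at which $V$ has trivial monodromy. By the N\'eron-Ogg-Shafarevich criterion, the abelian variety has good reduction at $w$. So $w$ has a centre on $\mathcal A$, and hence on $Z$, since $Z\to\mathcal A$ is proper.
\end{proof}

\subsection{Monodromy of extensions}
The next lemma is a geometric form of Kummer theory; compare \cite{And}.

\begin{lemma}\label{kummer}
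In the situation of \eqref{ext}, suppose that $P$ generates $A$. Let $\pi'\subset\pi_1(W)$ have finite index, and let $M\subset V_{\Q_\ell}$ be a $\pi'$-stable subspace such that $E_{\Q_\ell}/M\to\Q_\ell$ has a $\pi'$-equivariant section. Then $M+V_{\Q_\ell}^{\pi_1(W)}=V_{\Q_\ell}$.
\end{lemma}

\begin{proof}
Enlarge $K$ and divide $A$ by its constant part, whose homology is fixed by $\pi_1(W)$. We may then assume that $A$ has trivial $\overline K(W)/\overline K$-trace, and we must show that $M=V_{\Q_\ell}$. Shrinking $\pi'$ and enlarging $K$ again, we may assume that the closure of $\pi'$ is normal in the arithmetic fundamental group $\Pi$ of $W$.

The subspaces $M$ as in the statement are closed under intersection. Indeed, by semisimplicity $V_{\Q_\ell}/(M\cap M')$ is a direct summand of $V_{\Q_\ell}/M\oplus V_{\Q_\ell}/M'$. So we may take $M$ to be the smallest one, and it is then stable under $\Pi$.

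By Faltings \cite[Ch.~VI]{FW}, $V_{\Q_\ell}$ is a semisimple $\Pi$-module with commutant $\End(A)\otimes\Q_\ell$. Thus $M=\ker\alpha$ for some $\alpha$ in this algebra. The Kummer class of $\alpha(P)\in A(\overline K(W))\otimes\Q_\ell$ vanishes on $\pi'$, hence on $\pi_1(W)$. By the Lang-N\'eron theorem $A(\overline K(W))$ is finitely generated, so the $\ell$-adic Kummer map is injective, and $\alpha(P)=0$. Since $P$ generates, evaluation at $P$ is injective on $\End(A)\otimes\Q$, and so on $\End(A)\otimes\Q_\ell$. Hence $\alpha=0$.
\end{proof}

Let $E$ be an admissible variation of mixed Hodge structure which extends a polarizable variation of type $(0,0)$ by a polarizable variation $V$ of weight $-1$. We call $E$ \emph{transcendental} if the very general fibre of $V_\Q$ has no non-zero Hodge substructure of type $\{(-1,0),(0,-1)\}$.

\begin{lemma}\label{tame}
Let $E$ be transcendental, and let $F$ be a smooth locally closed subvariety through a very general point. If $V$ has finite monodromy on $F$, then so does $E$.
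\end{lemma}

\begin{proof}
On a finite covering $F'$ of $F$, both $V$ and $E/V$ are constant. The monodromy of $E$ is then given by a map $H_1(F',\Q)\to\Hom(E/V,V)_\Q$, which is a morphism of mixed Hodge structures \cite{HZ}. Its image is a quotient of $H_1(F',\Q)$ of weight $-1$. So it has type $\{(-1,0),(0,-1)\}$, and it is zero.
\end{proof}

\section{Coverings of moduli spaces}

The results of this section are unconditional, and all varieties are complex.

\subsection{A criterion for general type}
For an element $\gamma$ acting on a finite set $O$, let $\mathrm{fix}(\gamma,O)$ be the proportion of points that it fixes.

\begin{thm}\label{gt}
Let $Y$ be a smooth variety of dimension $n>0$, let $\rho\colon\pi_1(Y)\to\Gamma$ be a surjection, and let $\Gamma_0\subset\Gamma$ be a torsion-free normal subgroup of finite index, with associated covering $Y_0$. Suppose that $Y_0$ is birational to a smooth variety $Z$ of log general type, and that $\rho(\gamma_w)\ne1$ for every divisorial valuation $w$ with no centre on $Z$.

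Let $O_k$ be finite transitive $\pi_1(Y)$-sets such that $\mathrm{fix}(\gamma,O_k)\to0$ for every $\gamma\notin\ker\rho$. Then the corresponding coverings $Y_k$ are of general type for $k$ large.
\end{thm}

\begin{proof}
For a rational $m$-canonical form $s\neq0$ and a divisorial valuation $v$, put
$$a_v(s)=1+\ord_v(s)/m.$$
The form is regular on smooth projective models exactly when $a_v(s)\ge1$ for all $v$. If $w$ lies above $v$ in a finite extension, then $a_w(s)=e(w/v)\,a_v(s)$.

\emph{Step 1: forms on $Y$.} Let $\overline Z$ be a compactification of $Z$ with simple normal crossing boundary $\Delta$. For a suitable $m_0$, the sections of $m_0(K_{\overline Z}+\Delta)-\Delta$ define a birational map. Such a section $s$ satisfies $a_w(s)>0$ for all $w$. It satisfies $a_w(s)\ge1$ if $w$ has a centre on $Z$, and in particular if $\rho(\gamma_w)=1$.

The product $N(s)$ of its conjugates under $\Gamma/\Gamma_0$ is an $m$-canonical form on $Y$, where $m=m_0[\Gamma:\Gamma_0]$. Let $o(v)\le\infty$ be the order of $\rho(\gamma_v)$. If $o(v)$ is finite, then $Y_0\to Y$ has ramification index $o(v)$ above $v$, because $\Gamma_0$ is torsion-free, and the valuations above $v$ have trivial monodromy. Therefore, for every $v$,
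\begin{equation}\label{disc}
a_v(N(s))\ge\max\{1/m,\ 1/o(v)\}.
\end{equation}
The identity $N(s+ts')/N(s')=\prod_\sigma(\sigma(s/s')+t)$, for $t\in\C$, shows that $s/s'$ is algebraic over the field generated by ratios of norms. So there are norms $s_0,\dots,s_r$ which define a generically finite map $Y\dashrightarrow\mathbb P^r$.

Put $c_v=\min_ia_v(s_i)$. The set $\Sigma$ of valuations with $c_v<1$ is finite. To see this, take a model on which the divisor of $s_i$ has simple normal crossings. A valuation with $a_v(s_i)<1$ has log discrepancy zero with respect to the support of this divisor, so it is monomial. By \eqref{disc}, the sum of its weights is less than $m$.

Shrinking $Y$, we write $Y=\overline Y\setminus D$ with $\overline Y$ smooth and projective and $D$ a simple normal crossing divisor. We arrange that each $v\in\Sigma$ corresponds to a component $D_v$ of $D$, and that the map to $\mathbb P^r$ is a morphism on $\overline Y$. Let $H$ be the pullback of $\mathcal O(1)$, with coordinate sections $x_i$. It is nef and $H^n>0$. Fix a very ample $L$ such that $L-H$ and all the $L+D_v$ are globally generated. None of these choices depends on $k$.

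\emph{Step 2: the bad divisors.} Let $\pi\colon\overline Y_k\to\overline Y$ be the normalization of $\overline Y$ in $Y_k$, of degree $d_k=|O_k|$. For $v\in\Sigma$, call a component $w$ of $\pi^{-1}(D_v)$ \emph{bad} if $e(w/v)c_v<1$. By \eqref{disc}, the index $e=e(w/v)$ then satisfies $e<m$ and $\rho(\gamma_v^e)\ne1$.

The ramification indices above $v$ are the lengths of the cycles of $\gamma_v$ on $O_k$. Let $b_v$ be the sum of $e(w/v)\deg(w/v)$ over the bad components. Then $b_v$ is at most the total number of fixed points of the finitely many elements $\gamma_v^e$ just described. By hypothesis,
\begin{equation}\label{small}
b_v/d_k\to0\quad\text{as }k\to\infty.
\end{equation}

The points of $\overline Y_k$ above a point of $D_v$ correspond to the orbits of the local fundamental group on $O_k$. This group is abelian, so the cycles of $\gamma_v$ within one orbit have the same length. Thus bad components do not meet the other components of $\pi^{-1}(D_v)$. They support an open and closed subscheme $B_v$ of $\pi^*D_v$. It is a Cartier divisor with normal bundle $\pi^*\mathcal O(D_v)|_{B_v}$, and $\pi_*[B_v]=b_v[D_v]$.

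\emph{Step 3: counting sections.} Let $R_q\subset H^0(\overline Y_k,q\pi^*H)$ be the space of sections vanishing on $qmB_v$ for all $v\in\Sigma$. Its codimension is at most
$$\sum_{v\in\Sigma}\ \sum_{0\le i<qm}h^0\big(B_v,\pi^*(qH-iD_v)\big).$$
The divisor $q(L-H)+i(L+D_v)+(qm-i)L$ is globally generated. Multiplying by a general section of it, we bound each term by
$$h^0\big(B_v,q(m+1)\pi^*L\big)=b_v\,(L^{n-1}\cdot D_v)\frac{(q(m+1))^{n-1}}{(n-1)!}+O(q^{n-2}).$$
So there is a constant $C$, independent of $k$, such that
$$\dim R_q\ge\Big(d_k\frac{H^n}{n!}-C\sum_{v\in\Sigma}b_v\Big)q^n+O_k(q^{n-1}).$$
By \eqref{small}, the leading coefficient is positive for $k$ large.

To $t\in R_q$ attach the $qm$-canonical form $(t/x_i^q)\,s_i^q$ on $Y_k$, which does not depend on $i$. Let $w$ be a divisorial valuation of $\C(Y_k)$ above $v$, and choose $i$ such that $x_i$ generates $\pi^*H$ at the centre of $w$. The form satisfies
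$$a_w\ge e(w/v)c_v+w(t)/(qm).$$
If $w$ is bad, the second term is at least $1$. Otherwise the first term is. So all these forms are regular, and $Y_k$ is of general type.
\end{proof}

\subsection{Towers attached to an $\ell$-adic vector}
Let $\E$ be a $\Z_\ell$-local system on a smooth variety $W$, and let $e$ be a vector in its fibre at the base point. Let $G\subset\GL(\E)$ be the closure of the monodromy group. We denote by $W(e,n)$ the connected covering of $W$ given by the orbit of $e$ in $\E/\ell^n$. We say that $e$ is \emph{of general type} if some $W(e,n)$ dominates a positive-dimensional variety of general type. If the image of $e$ in a quotient of $\E$ is of general type, then so is $e$.

\begin{prop}\label{tower}
Let $V$ be a $\Z$-local system with a base $f$, such that $\E$ has finite monodromy on the general fibre of $f$. Suppose that every $\gamma\in\pi_1(W)$ which fixes pointwise a non-empty open subset of $Ge$ acts trivially on $V$. Then $e$ is of general type.
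\end{prop}

\begin{proof}
Let $O_n$ be the orbit of $e$ modulo $\ell^n$. Then $\mathrm{fix}(\gamma,O_n)$ is the Haar measure of $\{g\in G:\gamma ge\equiv ge\bmod\ell^n\}$. It tends to the measure of the zero set of the analytic map $g\mapsto\gamma ge-ge$ on the compact $\ell$-adic Lie group $G$. Such a set has measure zero unless it has an interior point, and the map $G\to Ge$ is open. So $\mathrm{fix}(\gamma,O_n)\to0$ whenever $\gamma$ acts non-trivially on $V$.

Let $\Phi$ be the image in $\GL(V)\times\GL(\E)$ of the fundamental group of the general fibre. It is a finite normal subgroup of the image of $\pi_1(W)$. Its orbits on $O_n$ have equal size, and $\pi_1(Y)$ acts transitively on $O_n/\Phi$. We have
$$\mathrm{fix}(\gamma,O_n/\Phi)\le\sum_{\phi\in\Phi}\mathrm{fix}(\phi\gamma,O_n),$$
which tends to zero if $\gamma$ is non-trivial in $\Gamma/F$. Theorem \ref{gt}, applied to $\pi_1(Y)\to\Gamma/F$, shows that the covering of $Y$ given by $O_n/\Phi$ is of general type for $n$ large. It is dominated by $W(e,n)$.
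\end{proof}

\begin{prop}\label{hodge}
Let $E$ be either a polarizable variation of Hodge structure $V$, or a transcendental extension with weight $-1$ part $V$. Then every $e\in E_\ell$ with infinite orbit is of general type.
\end{prop}

\begin{proof}
Let $G_n$ be the stabilizer of $e$ modulo $\ell^n$, and let $M_n$ be the $\Q_\ell$-span of the differences of elements of $G_ne$. These spaces decrease, so they equal a fixed $M$ for $n\ge n_0$. We have $M\subset V_{\Q_\ell}$, because $E/V$ has finite monodromy. Replace $W$ by $W(e,n_0)$. Now $M$ is $G$-stable, and it is spanned by the differences of elements of any non-empty open subset of $Ge$.

Write $V_\Q=V'_\Q\oplus V''_\Q$, where $V'_\Q$ is the sum of the isotypic components to which $M$ projects non-trivially. Let $V'\subset E'$ be the images of $V\subset E$ in $E_\Q/V''_\Q$, and let $e'$ be the image of $e$. The absolutely irreducible constituents of an irreducible rational representation are Galois conjugate, and so have the same kernel. Hence an element of $\pi_1(W)$ which is trivial on $M$ is trivial on $V'$.

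The projection to $E'_{\Q_\ell}$ is injective on $e+M$. So $e'$ has infinite orbit, and an element of $\pi_1(W)$ fixing a non-empty open subset of $Ge'$ is trivial on $V'$. By Lemma \ref{tame} (which is not needed if $E=V$), the monodromy of $V'$ is infinite, and $E'$ has finite monodromy on the general fibre of the period map of $V'$. Propositions \ref{purebase} and \ref{tower} show that $e'$ is of general type.
\end{proof}

\section{Proofs}

We begin with the unconditional half of the main theorem.

\begin{proof}[Proof of Theorem \ref{main} (1)]
After composing $\varphi=(\varphi_1,\dots,\varphi_r)$ with an isogeny, we may assume that $\Loc(\varphi(P))$ is stable under $B\times0$. We may enlarge $K$ and replace $S$ by a generically finite covering. So we assume that $\varphi$ is defined over $S$, and that $B$ is the pullback of an abelian scheme $\mathcal B\to T$ by a dominant map $S\to T$, with $\dim T=\var(B)$.

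Let $X\subset\mathcal B^r$ be the closure of the image of $\varphi(P)$. Then $X=\mathcal B\times_TX_1$ for some $X_1\subset\mathcal B^{r-1}$. For $n\in\Z$, the subvariety $X^{(n)}\subset X$ given by $x_1=nx_2$ is isomorphic to $X_1$. The union of the $X^{(n)}$ is dense in $X$, because $\varphi_2(P)$ generates $B$. By Noether normalization, $X_1$ has a dense set of points of bounded degree. So this union contains a set of points of bounded degree which is dense in $X$.

Complete $S\to X$ to a dominant generically finite map $S\dashrightarrow X\times\mathbb P^k$. The preimages of our points, paired with points of $\mathbb P^k(K)$, form a dense set of bounded degree. At each of them, $P(s)$ is killed by one of the non-zero homomorphisms $\varphi_1-n\varphi_2$.
\end{proof}

\subsection{Consequences of Bombieri-Lang}
From now on we assume the Bombieri-Lang conjecture. A sequence of closed points is \emph{generic} if every proper closed subset contains only finitely many of its terms. A dense set of closed points of a positive-dimensional variety contains a generic sequence, since there are countably many closed subsets over $K$.

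\begin{lemma}\label{limit}
Let $\E$ be a lisse $\Z_\ell$-sheaf on a smooth variety $W/K$, and let $w_j\in W(K)$ be a generic sequence. Let $e_j\in\E_{\bar w_j}$ be vectors such that, for each $n$, almost all $e_j$ are Galois invariant modulo $\ell^n$. Transport them to the base point along paths in $W(\C)$, and let $e$ be a limit point. Then $e$ is not of general type.
\end{lemma}

\begin{proof}
For infinitely many $j$, the class of $e_j$ is a $K$-point of the finite \'etale $W$-scheme $\E/\ell^n$ which lies on the component $W(e,n)$. So this component is defined over $K$ and has dense $K$-points. Suppose that it dominates a positive-dimensional variety of general type over $\C$. By spreading out and specializing, it does so over a number field. This contradicts the conjecture.
\end{proof}

\begin{lemma}\label{weil}
Let $x_j\colon\Spec K_j\to S$ be points with $[K_j:K]\le d$ whose images form a generic sequence. After passing to a subsequence, there are a smooth variety $W/K$, a generic sequence $w_j\in W(K)$, a finite \'etale map $q\colon U\to W$ and a map $u\colon U\to S$ with the following properties. The restriction of $u$ to $U_{w_j}$ is $x_j$, and $u$ is dominant on every geometric component of $U$.
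\end{lemma}

\begin{proof}
We may assume that the degree is a constant $\delta$. Embed $\Spec K_j$ in $S\times\mathbb A^1$ using a primitive element. This gives a $K$-point $w_j$ of the space of unordered $\delta$-tuples of distinct points of $S\times\mathbb A^1$. Choose a subsequence with minimal Zariski closure. It is generic in this closure, which is geometrically irreducible since its $K$-points are dense. Let $W$ be the smooth locus of the closure and let $U$ be the universal tuple. Having a connected fibre, $U$ is irreducible over $K$. It dominates $S$, and its geometric components are conjugate.
\end{proof}

Note that the fundamental group of each component of $U_\C$ has image of finite index in $\pi_1(S)$. For a polarizable variation $H$, let $H^f\subset H$ be the subvariation of vectors with finite orbit. Then $H^f_\ell$ is the set of vectors of $H_\ell$ with finite orbit. In particular it is a lisse subsheaf over $K$ whenever $H_\ell$ is lisse over $K$. By semisimplicity, every non-zero vector of $(H/H^f)_\ell$ has infinite orbit, and the same holds for $q_*u^*(H/H^f)_\ell$.

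\begin{prop}\label{NL}
Let $f\colon\mathcal X\to S$ be smooth and projective. The points of degree at most $d$ at which the geometric Picard number exceeds its generic value are not Zariski dense.
\end{prop}

\begin{proof}
Let $H$ be $R^2f_*\Z(1)$ modulo torsion, and put $V=H/H^f$. A divisor class in $H^f$ stays of type $(1,1)$ under parallel transport. So at a jumping point there is a divisor class with non-zero image in $V$. Finite subgroups of $\GL_r(\Z)$ have bounded order, so this class is Galois invariant over an extension of bounded degree.

If the jumping points were dense, Lemma \ref{weil} would give primitive Galois invariant vectors in the fibres of $q_*u^*V_\ell$ at a generic sequence of $K$-points. A limit point $e$ is non-zero, so it has infinite orbit. Proposition \ref{hodge} now contradicts Lemma \ref{limit}.
\end{proof}

\begin{cor}\label{torsion}
\begin{enumerate}
\item For an abelian scheme $A\to S$, we have $\End(A_{\bar s})=\End(A_\Omega)$ at all points of degree at most $d$ of a dense open subset.
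\item The order of the rational torsion subgroup of an abelian variety over a number field is bounded in terms of its dimension and the degree of the field.
\end{enumerate}
\end{cor}

\begin{proof}
The Picard number of $A_{\bar s}^2$ is twice that of $A_{\bar s}$ plus the rank of $\End(A_{\bar s})$. Endomorphism rings are saturated in $\End(H_1)$. So (1) follows from Proposition \ref{NL}, applied to $A\times_SA$.

Apply (1) and Noetherian induction to the moduli space of principally polarized abelian varieties with level $3$ structure. By Zarhin's trick, the rings $R=\End((\overline A\times\overline A^\vee)^4)$ fall into finitely many isomorphism classes when the dimension and the degree are bounded. Now $\End(\overline A)=\epsilon R\epsilon$ for an idempotent $\epsilon$, and by the Jordan-Zassenhaus theorem there are finitely many modules $R\epsilon$ up to isomorphism. So there are finitely many rings $\End(\overline A)$. This is Coleman's conjecture, which implies (2) by R\'emond's theorem \cite[Thm.~1.1]{Rem}; see also \cite[Thm.~3.4]{OSZ}.
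\end{proof}

\subsection{Proof of the main theorems}
Both Theorem \ref{main} (2) and Theorem \ref{fixed} reduce to the next statement.

\begin{prop}\label{key}
Let $W/K$ be smooth, and let $P$ be a generating section of an abelian scheme $A\to W$, with finite stabilizer. Let $\varphi_j\colon A\to Q_j\neq0$ be surjections of abelian schemes over $W$. Suppose that the representations $H_1(Q_j,\Q)$ of $\pi_1(W)$ are all isomorphic, and have the same kernel as $H_1(A,\Q)$. Then there is no generic sequence $w_j\in W(K)$ with $\varphi_j(P(w_j))=0$.
\end{prop}

\begin{proof}
Suppose that there is one. Then $(A,P)$ is not isotrivial, since $P(w_j)$ does not generate its fibre. Let $N_j$ be the identity component of $\ker\varphi_j$. The image of $P(w_j)$ in $A/N_j$ is a $K$-rational torsion point, whose order is bounded by Corollary \ref{torsion}. Replacing $P$ by a multiple, which Lemma \ref{stab} allows, we may assume that $P(w_j)\in N_j$ for all $j$.

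Let $V\subset E$ be as in \eqref{ext}. After passing to a subsequence, the direct summands $T_\ell N_j\subset V_\ell$ converge to a direct summand $N$. This means that, for each $n$, we have $N_j[\ell^n]=N/\ell^n$ for almost all $j$. So $N$ is a lisse subsheaf over $K$. Put $\E=E_\ell/N$.

Choose a compatible system of $\ell^n$-th roots of $P(w_j)$ in $N_j$, and let $e_j$ be its image in $\E$. Galois changes the system by elements of $T_\ell N_j$. So $e_j$ is invariant modulo $\ell^n$ for almost all $j$. Let $e$ be a limit point; it lies above $1\in\Z_\ell$. By Lemma \ref{limit}, it is enough to show that $e$ is of general type. Proposition \ref{mixedbase} provides a base for $V$ on whose general fibre $\E$ has finite monodromy. It remains to check the last hypothesis of Proposition \ref{tower}.

Let $\gamma\in\pi_1(W)$ fix pointwise a non-empty open subset of $Ge$. This subset contains $G'e'$ for some $e'\in Ge$ and some open subgroup $G'\subset G$. Let $M\subset V_{\Q_\ell}$ be the preimage of the span of the differences of elements of $G'e'$. Then $\gamma$ is trivial on $M/N_{\Q_\ell}$. Moreover, $M$ is stable under the preimage $\pi'$ of $G'$, and $e'$ gives a $\pi'$-equivariant section of $E_{\Q_\ell}/M\to\Q_\ell$. By Lemma \ref{kummer}, $M$ and the invariants of $\pi_1(W)$ span $V_{\Q_\ell}$. So $\gamma$ is trivial on $(V_\ell/N)_{\Q_\ell}$.

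This last representation is semisimple. Its character is the limit of the characters of the $H_1(Q_j,\Q)$, which are all equal. So it is isomorphic to $H_1(Q_j,\Q_\ell)$. By the hypothesis on kernels, $\gamma$ is trivial on $V$.
\end{proof}

Given sections $P_1,\dots,P_r$ of an abelian scheme $B$, a multiple $mP$ of $P=(P_1,\dots,P_r)$ generates an abelian subscheme $A\subset B^r$. We call $(A,mP)$ the \emph{associated pair}. A non-zero torsion section vanishes nowhere. So if a non-zero section $\sum a_iP_i$ vanishes at $s$, then $(a_i)$ defines a non-zero homomorphism $A\to B$ which kills $mP(s)$.

\begin{proof}[Proof of Theorem \ref{fixed}]
Suppose that injectivity fails along a generic sequence $s_j\in S(K)$. For the associated pair, we get non-zero homomorphisms $\varphi_j\colon A\to B$ killing $mP(s_j)$. They are surjective since $B_\Omega$ is simple. In particular $k_A=k_B$, and $mP$ has finite stabilizer by Lemma \ref{stab}. The representation $H_1(A,\Q)$ is contained in $H_1(B,\Q)^r$ and surjects onto $H_1(B,\Q)$, so the two have the same kernel. This contradicts Proposition \ref{key}.
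\end{proof}

In bounded degree we use Weil restriction. Some care is needed, because a quotient of the restriction can acquire an infinite stabilizer: the sum of $g$ conjugate points of a curve sweeps out its Jacobian. We avoid this by first making the relations span.

\begin{proof}[Proof of Theorem \ref{main} (2)]
Suppose that $S^{sp}_{\le d}$ contains a generic sequence $s_j$. After enlarging $K$ and $d$ and replacing $S$ by a generically finite covering, we may assume that all endomorphisms of $A_\Omega$ are defined over $S$. By Corollary \ref{torsion}, we may assume that the fibres at the $s_j$ have no others. Each $P(s_j)$ is killed by a non-zero endomorphism. Passing to a subsequence, we find a simple factor $B$ and non-zero homomorphisms $\varphi_j\colon A\to B$ with $\varphi_j(P(s_j))=0$.

Let $D=\End(B)\otimes\Q$. Choose the subsequence so that the $D$-span of the $\varphi_j$ is minimal, and let $\psi_1,\dots,\psi_r\in\Hom(A,B)$ be a basis of this span. The map $\psi\colon A\to B^r$ is surjective, and a multiple of each $\varphi_j$ factors through it. So we may replace $(A,P)$ by $(B^r,\psi(P))$, which is not flexible either. By minimality, we now have:
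\begin{equation}\label{span}
\text{the members of any subsequence of $(\varphi_j)$ have a finite common kernel.}
\end{equation}
If $r=1$, the points $P(s_j)$ are torsion, of bounded order by Corollary \ref{torsion}. This is impossible along a generic sequence. So $r\ge2$, and $P$ has finite stabilizer since the pair is not flexible.

Apply Lemma \ref{weil} to the $s_j$. Let $\tilde A,\tilde B,\tilde P,\tilde\varphi_j$ be the Weil restrictions along $q$ of the pullbacks by $u$. We have $\tilde\varphi_j(\tilde P(w_j))=0$. A multiple $P'$ of $\tilde P$ generates an abelian subscheme $A'\subset\tilde A$. Over an algebraic closure of $K(W)$, the pair $(\tilde A,\tilde P)$ is a product of pairs $(A_i,P_i)$. Each is a base change of the generic fibre of $(A,P)$, because $u$ is dominant. So $P_i$ generates $A_i$ and has finite stabilizer. It follows that $A'$ surjects onto each $A_i$, and that $P'$ has finite stabilizer by Lemma \ref{stab}.

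Put $Q_j=\tilde\varphi_j(A')$, which is non-zero. The semisimple representation $H_1(A',\Q)$ has finitely many quotients up to isomorphism. So we may assume that the $H_1(Q_j,\Q)$ are isomorphic. By \eqref{span}, $H_1(A',\Q)$ embeds into a finite sum of them, and hence has the same kernel. This contradicts Proposition \ref{key}.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{silverman}]
The group $A(S)$ is finitely generated. Let $(A',P')$ be the pair associated with a set of generators. If $\varphi\colon A'_\Omega\to B^r$ is a surjection with $B$ simple, then $B$ is a factor of $A_\Omega$, and
$$\dim\Loc(\varphi(P'))\le\mathrm{trdeg}(\Omega/k_B)=\dim S-\var(B)<\dim B.$$
A non-zero abelian subvariety of $B^r$ has dimension at least $\dim B$. So the stabilizer is finite, and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{curves}]
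Suppose that we have a sequence of pointed curves with distinct relation lattices, either over a fixed field, or in bounded degree with $n\le g$. View them as points of the Hilbert scheme of tricanonically embedded pointed curves. A subsequence is generic in a smooth locally closed subvariety $S$; in the second case we may enlarge the base field for this. Let $C/\Omega$ be the geometric generic curve. Its Jacobian $J$ is simple, since a splitting would specialize.

Put $P_i=(2g-2)p_i-K_C$ and $P=(P_1,\dots,P_n)$. It is enough to show that the group generated by the $P_i$ specializes injectively at almost all points of our sequence. By Torelli's theorem, $C$ is defined over $k_J$. So is its image $C'\subset J$ under $x\mapsto(2g-2)x-K_C$, and $\Loc(P)\subset(C')^n$. Since $J$ is simple of dimension at least $2$, the variety $(C')^n$ contains no translate of a non-zero abelian subvariety. Theorem \ref{fixed} now gives (1).

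Let $n\le g$, and suppose that the associated pair $(A,mP)$ is flexible, by means of $\varphi\colon A\to J^r$. Then $\varphi(m\Loc(P))$ has dimension at least $g$. This forces $n=g$ and $\Loc(P)=(C')^g$, and $\varphi(m\Loc(P))$ is a translate of an abelian subvariety of dimension $g$. But the differences of points of $(C')^g$ generate $J^g$. So the image of $\varphi$ has dimension $g$, contradicting $r\ge2$. Hence Theorem \ref{main} applies.

Finally let $n>g$. Fix a curve with simple Jacobian over a number field, with rational points $p_{g+1},\dots,p_n$ such that $P_n$ is not torsion. The map $C^g\to J$ given by $P_1+\dots+P_g$ is surjective. So each point $bP_n$, for $b\in\Z$, has a preimage of bounded degree. The resulting lattice contains $(1,\dots,1,0,\dots,0,-b)$, and contains no non-zero multiple of $(0,\dots,0,1)$. These lattices are therefore distinct.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cycles}]
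The group $\Lambda$ is free, and we may replace it by a subgroup of finite index. Let $H$ be $R^{2p-1}f_*\Z(p)$ modulo torsion. After shrinking $S$, the cohomology of the complement of the supports of a basis of $\Lambda$ gives an admissible variation
$$0\to H\to E\to\Lambda\to0.$$
The sheaf $E_\ell$ is lisse over $K$, and its fibre at $s$ represents the $\ell$-adic Abel-Jacobi map \cite[\S9]{Jan}.

Let $V^t\subset E^t$ be the images of $H\subset E$ in $E_\Q/(H^f_\Q+H^{ab})$. The extension $E^t$ is transcendental. The variation $H_\Q/H^{ab}$ is the sum of $V^t_\Q$ and a part with finite monodromy, in which the classes of $\Lambda$ vanish by Lemma \ref{tame}. So $\Lambda\otimes\Q_\ell$ injects into $H^1(\pi',V^t_{\Q_\ell})$ for every subgroup $\pi'\subset\pi_1(S)$ of finite index. In other words, every vector of $E^t_\ell$ with non-zero image in $\Lambda_\ell$ has infinite orbit.

Suppose that injectivity fails along a generic sequence $s_j$ of bounded degree. A cycle which dies over $\overline K$ is torsion over the residue field. So the fibre of $(E/H^f)_\ell$ at $s_j$ contains a primitive Galois invariant vector. Lemma \ref{weil} gives a non-zero limit point $e\in q_*u^*(E/H^f)_\ell$. If $e$ lies in $q_*u^*(H/H^f)_\ell$, it has infinite orbit there. Otherwise its image in the transcendental extension $q_*u^*E^t_\ell$ has infinite orbit. In both cases Proposition \ref{hodge} contradicts Lemma \ref{limit}.
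\end{proof}

\subsection{Final remarks}
Valloni \cite[\S4]{Val} asks whether the positive-dimensional components of the closure of the rational points in the Noether-Lefschetz locus lie in that locus. Under the Bombieri-Lang conjecture, Proposition \ref{NL} applied to a family over a covering of each component shows that they do. Theorem \ref{main} answers the same question for the specialization locus. Every component of the closure of $S^{sp}_{\le d}$ either lies in $S^{sp}$ or carries a flexible pair, and the second case does occur.

Our arguments give no control on the exceptional closed subsets, nor on their dependence on $d$. It would also be interesting to extend the classification to semi-abelian schemes, where the extension itself can split at special points.

\begin{thebibliography}{BCGT}

\bibitem[AV]{AV} D. Abramovich and A. V\'arilly-Alvarado, \emph{Level structures on abelian varieties, Kodaira dimensions, and Lang's conjecture}, Adv. Math. 329 (2018).

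\bibitem[And]{And} Y. Andr\'e, \emph{Mumford-Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).

\bibitem[BBT]{BBT} B. Bakker, Y. Brunebarbe and J. Tsimerman, \emph{o-minimal GAGA and a conjecture of Griffiths}, Invent. Math. 232 (2023).

\bibitem[BCGT]{BCGT} F. Barroero, L. Capuano, T. Ge and F. Tropeano, \emph{Degeneracy loci and unlikely intersections in abelian schemes}, arXiv:2610.06518.

\bibitem[Bru]{Bru} Y. Brunebarbe, \emph{Increasing hyperbolicity of varieties supporting a variation of Hodge structures with level structures}, preprint (2020).

\bibitem[BC]{BC} Y. Brunebarbe and B. Cadorel, \emph{Hyperbolicity of varieties supporting a variation of Hodge structure}, Int. Math. Res. Not. (2020).

\bibitem[Cad]{Cad} A. Cadoret, \emph{Degeneration locus of $\Q_p$-local systems: conjectures}, preprint.

\bibitem[CT]{CT} A. Cadoret and A. Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations} I, II, Duke Math. J. 161 (2012) and 162 (2013).

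\bibitem[Del]{Del} P. Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in Discrete groups in geometry and analysis, Progr. Math. 67 (1987).

\bibitem[FW]{FW} G. Faltings, G. W\"ustholz et al., \emph{Rational points}, Vieweg, 1984.

\bibitem[Ge]{Ge} T. Ge, \emph{Intersecting subvarieties of abelian schemes with group subschemes I}, arXiv:2411.16108.

\bibitem[Gri]{Gri} P. Griffiths, \emph{Periods of integrals on algebraic manifolds III}, Publ. Math. IH\'ES 38 (1970).

\bibitem[HZ]{HZ} R. Hain and S. Zucker, \emph{Unipotent variations of mixed Hodge structure}, Invent. Math. 88 (1987).

\bibitem[Hol]{Hol} D. Holmes, \emph{Torsion points and height jumping in higher-dimensional families of abelian varieties}, arXiv:1604.04563.

\bibitem[Jan]{Jan} U. Jannsen, \emph{Mixed motives and algebraic K-theory}, Lecture Notes in Math. 1400, 1990.

\bibitem[KP]{KP} S. Kov\'acs and Zs. Patakfalvi, \emph{Projectivity of the moduli space of stable log-varieties and subadditivity of log-Kodaira dimension}, J. Amer. Math. Soc. 30 (2017).

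\bibitem[N\'er]{Ner} A. N\'eron, \emph{Probl\`emes arithm\'etiques et g\'eom\'etriques rattach\'es \`a la notion de rang d'une courbe alg\'ebrique dans un corps}, Bull. Soc. Math. France 80 (1952).

\bibitem[OSZ]{OSZ} M. Orr, A. Skorobogatov and Yu. Zarhin, \emph{On uniformity conjectures for abelian varieties and K3 surfaces}, Amer. J. Math. 143 (2021).

\bibitem[R\'em]{Rem} G. R\'emond, \emph{Conjectures uniformes sur les vari\'et\'es ab\'eliennes}, Q. J. Math. 69 (2018).

\bibitem[Sch]{Sch} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

\bibitem[Sil]{Sil} J. Silverman, \emph{Heights and the specialization map for families of abelian varieties}, J. Reine Angew. Math. 342 (1983).

\bibitem[Tur]{Tur} G. Turcas, \emph{On Serre's uniformity question and the Bombieri-Lang conjecture}, arXiv:2612.13015.

\bibitem[Uen]{Uen} K. Ueno, \emph{Classification theory of algebraic varieties and compact complex spaces}, Lecture Notes in Math. 439, 1975.

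\bibitem[Val]{Val} D. Valloni, \emph{Rational points in the Noether-Lefschetz locus of moduli spaces of K3 surfaces}, arXiv:2210.07375.

\bibitem[Zuo]{Zuo} K. Zuo, \emph{On the negativity of kernels of Kodaira-Spencer maps on Hodge bundles and applications}, Asian J. Math. 4 (2000).

\end{thebibliography}

\end{document}
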